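# Small ball quotients are arithmetic, and the geography of surfaces with $p_g=q=2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth compact quotient of the complex 2-ball with Euler number less than 12 is arithmetic. Combined with the Prasad–Yeung and Cartwright–Steger enumeration, this shows that no minimal surface of general type has $p_g=q=2$ and $K^2=9$. The values of $K^2$ for $p_g=q=2$ are therefore exactly $4,\dots,8$. At the maximal value $K^2=8$ we construct a new two-dimensional family, whose members are not uniformized by the bidisk.

## 1. Introduction

We work over $\mathbb C$. We write $e$ for the topological Euler number and $\mathbb B\subset\mathbb P^2$ for the complex 2-ball.

### Previous results

A minimal surface of general type with $p_g=q=2$ satisfies $4\le K^2\le 9$, by the inequalities of Debarre and Bogomolov–Miyaoka–Yau. The state of the classification is as follows (see [AC]).

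- The case $K^2=4$ was classified by Ciliberto, Mendes Lopes and Pardini [CMP], and $K^2=5,6$ by Du, Jiang and Zhang [DJZ].
- For $K^2=7$ there are Rito's surfaces and the Cancian–Frapporti family studied by Pignatelli and Polizzi [PP].
- For $K^2=8$ the known surfaces are those isogenous to a product of curves [Pe] and the two rigid surfaces of Polizzi, Rito and Roulleau [PRR].
- A surface with $K^2=9$ would be a ball quotient with $e=3$.

The *arithmetic* ball quotients with $e=3$ were enumerated by Prasad–Yeung [PY] and Cartwright–Steger [CS], and none has $q=2$. So the problem for $K^2=9$ is arithmeticity.

Klingler [Kl] and Yeung [Y1] proved arithmeticity for fake projective planes, using that their Picard number is one. Yeung [Y2] asserted it for all surfaces of general type with $e=3$, and the resulting classification has been quoted, for instance in [CKY]. However, Alessandro and Catanese [AC, Introduction] write that the case $p_g=q=2$, $K^2=9$ "is believed not to occur" and that "all the proposed proofs are up to now wrong (including also their amendments)". It is also treated as open in [DJZ].

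### New results

The Euler number of a smooth compact ball quotient is $3\chi(\mathcal O)$, a positive multiple of 3. We prove arithmeticity for the three smallest values, with no hypothesis on the Picard number or the irregularity.

**Theorem A.** *Let $\Gamma\subset \mathrm{PU}(2,1)$ be a torsion-free cocompact lattice and $X=\Gamma\backslash\mathbb B$. If $\Gamma$ is not arithmetic, then $e(X)\ge 12$. If moreover $\Gamma$ lifts to $\mathrm{SU}(2,1)$, then $e(X)\ge18$.*

I know of no earlier arithmeticity theorem covering all ball quotients with $e=6$ or $e=9$. The case $e=3$ gives a proof of the statement asserted in [Y2].

**Theorem B.** *A minimal surface of general type with $\chi(\mathcal O)=1$ and $K^2=9$ is a fake projective plane or the Cartwright–Steger surface. In particular, minimal surfaces of general type with $p_g=q=2$ exist exactly for $K^2\in\{4,5,6,7,8\}$.*

Thus 8 is the maximal value. Our last theorem shows that the known list at this value is incomplete.

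**Theorem C.** *There is a two-dimensional family of surfaces $S$ with ample canonical class, $p_g=q=2$ and $K^2=8$, with the following properties.*

1. *The Albanese map is finite of degree 4, and the Albanese surface of a very general member is simple.*
2. *The universal cover of $S$ is not the bidisk.*
3. *The family is open in the moduli space. It meets no connected component containing a surface isogenous to a product or a surface of [PRR].*

The proofs of Theorems A and C use no computer. Theorem B uses the computer-assisted enumeration (R5) below, which I quote and have not rechecked. The full classification for $K^2=7,8$ remains open.

### Method and credit

Integrality of $\Gamma$ follows from a theorem of Esnault and Groechenig, as observed in [BU] and [BFMS]. If $\Gamma$ is not arithmetic, a Galois conjugate then produces an equivariant holomorphic map $f:\mathbb B\to\mathbb B$ that is not an automorphism. Its Jacobian gives a decomposition $K_X=M+D$. This decomposition underlies the archimedean step of [Kl] and [Y1], and related intersection numbers are studied in [KM].

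Three facts replace the hypothesis of Picard number one:

- $f$ is always generically of rank two;
- both $M$ and $D$ are nef and big, by the Schwarz lemma;
- $M\equiv\pm K_X$ modulo $3\operatorname{Pic}(X)$.

The Hodge index theorem then gives the bound. Theorem C applies Recillas' trigonal construction [Re] to a product of two genus 2 curves.

## 2. Quoted results

In Sections 2–5, $\Gamma$ and $X$ are as in Theorem A. Let $\widetilde\Gamma\subset\mathrm{SU}(2,1)$ be the preimage of $\Gamma$, a central extension by the group $\mu_3$ of cube roots of unity. By Selberg's lemma we can fix a torsion-free normal subgroup $\Gamma_0\subset\widetilde\Gamma$ of finite index. It is the fundamental group of the smooth projective surface $\Gamma_0\backslash\mathbb B$. Put
$$k=\mathbb Q(\operatorname{tr}\operatorname{Ad}\gamma:\gamma\in\Gamma)\subset\mathbb R .$$
Field automorphisms $\sigma\in\operatorname{Aut}(\mathbb C)$ act on matrices entrywise.

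**(R1) Density and rigidity** (Borel; Weil [We]). The group $\Gamma_0$ is Zariski dense in $\mathrm{SL}_3(\mathbb C)$, and $H^1(\Gamma_0,\mathfrak{sl}_3(\mathbb C))=0$. Both properties pass to $\sigma(\Gamma_0)$.

**(R2) Integrality** [EG, Theorem 1.1]. Let $\mathbb V$ be an irreducible complex local system with trivial determinant on a smooth projective variety. If $H^1(\operatorname{End}^0\mathbb V)=0$, then $\mathbb V$ is defined over the ring of integers of a number field.

Hence the eigenvalues of elements of $\Gamma_0$ are algebraic integers. Taking powers, the same holds for $\widetilde\Gamma$. So every $\operatorname{tr}\operatorname{Ad}\gamma=\operatorname{tr}(\gamma)\operatorname{tr}(\gamma^{-1})-1$ is an algebraic integer.

**(R3) Hodge structures** [Si, Lemma 4.5], [De, 1.13]. A local system as in (R2) underlies a polarized complex variation of Hodge structure. The Hodge decomposition is unique up to shifting the indices, and the polarization is unique up to a real scalar.

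Concretely, for $\tau:\Gamma_0\to\mathrm{SL}_3(\mathbb C)$, such a variation consists of an invariant Hermitian form $h$ and a smooth, equivariant, $h$-orthogonal decomposition
$$\mathbb C^3=\bigoplus_p H^p(z),\qquad z\in\mathbb B.$$
The form $(-1)^ph$ is positive definite on $H^p$. The bundles $F^p=\bigoplus_{r\ge p}H^r$ are holomorphic and satisfy $dF^p\subset F^{p-1}\otimes\Omega^1$.

**(R4) Arithmeticity criterion** (Vinberg, Mostow; see [DM, §12]). Suppose that all $\operatorname{tr}\operatorname{Ad}\gamma$ are algebraic integers, and that $\sigma(\widetilde\Gamma)$ is relatively compact whenever $\sigma|_k\neq\mathrm{id}$. Then $\Gamma$ is arithmetic.

**(R5) Enumeration** ([PY], [CS]; see also the introductions of [CKY] and [BY]). If $\Gamma$ is arithmetic and $e(X)=3$, then $X$ is a fake projective plane, with $q=0$, or the Cartwright–Steger surface, with $q=1$.

## 3. Equivariant maps to the plane have rank two

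A period map of rank one need not factor through an algebraic curve, as irreducible quotients of the bidisk show. We therefore exclude such maps directly.

**Lemma 1.** *Let $\tau:\Gamma\to\mathrm{PGL}_3(\mathbb C)$ be injective with Zariski dense image. Then every $\tau$-equivariant holomorphic map $f:\mathbb B\to\mathbb P^2$ has generic rank two.*

*Proof.* By density, $f$ is not constant. Suppose that its generic rank is one. The set $U=\{df\ne0\}$ is open, dense, connected and $\Gamma$-invariant. Near each point of $U$, the map $f$ is a submersion onto a germ of a smooth plane curve.

Let $J$ be the variety of 7-jets of smooth unparametrized curve germs in $\mathbb P^2$. The group $\mathrm{PGL}_3(\mathbb C)$ acts algebraically on $J$. Taking the jet of the image germ defines an equivariant holomorphic map $j:U\to J$.

Choose affine coordinates $(x,y)$ on a chart meeting $f(\mathbb B)$, with $x\circ f$ nonconstant. They give coordinates $(x,y_0,\dots,y_7)$ on a chart of $J$, where $y_i=d^iy/dx^i$. The coordinates of $j$ extend meromorphically to $\mathbb B$. Indeed, if $v$ is a constant vector field with $v(x\circ f)\not\equiv0$, then
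$$y_{i+1}\circ j=\frac{v(y_i\circ j)}{v(x\circ f)}.$$

Let $V\subset J$ be the Zariski closure of $j(U)$. It is irreducible because $U$ is a connected manifold, and it is $\mathrm{PGL}_3(\mathbb C)$-invariant by density. By Rosenlicht's theorem [Ro], either $V$ has a nonconstant invariant rational function, or it contains an open orbit.

*Case 1: there is a nonconstant invariant rational function $I$.*

Then $I\circ j$ is a nonconstant $\Gamma$-invariant meromorphic function on $\mathbb B$, so it defines a rational function $u$ on $X$. Near a general point it is a function of $x\circ f$. Hence $f$ is locally constant along the lifts of a general level curve of $u$.

Resolve the indeterminacy of $u$ and take the Stein factorization. This gives a fibration $X'\to B$ over a curve, with $\pi_1(X')=\Gamma$. Let $N\subset\Gamma$ be the image of the fundamental group of a general fibre $F$.

The subgroup $N$ is normal, by the homotopy sequence of the smooth part of the fibration. It is nontrivial, since otherwise the nonconstant map $F\to X$ would lift to $\mathbb B$. Since $f$ is constant on a connected lift of $F$, the group $\tau(N)$ fixes a point of $\mathbb P^2$. So the Zariski closure of $\tau(N)$ is a nontrivial proper normal subgroup of the simple group $\mathrm{PGL}_3(\mathbb C)$, a contradiction.

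*Case 2: $V$ contains an open orbit.*

Then the image of $f$ contains a germ $y=\phi(x)$ all of whose 7-jets lie in this orbit. For $A\in\mathfrak{sl}_3(\mathbb C)$, let $\xi_A\partial_x+\eta_A\partial_y$ be the associated vector field on $\mathbb P^2$, and put
$$Q_A(x)=\eta_A(x,\phi(x))-\phi'(x)\,\xi_A(x,\phi(x)).$$
By the prolongation formula [Ol, Theorem 2.36], the vector induced by $A$ on $J$ at a jet of $\phi$ is
$$\xi_A\,\partial_x+\sum_{i=0}^7\bigl(Q_A^{(i)}+\xi_A\,\phi^{(i+1)}\bigr)\partial_{y_i}.$$

The curve of jets of $\phi$ has tangent vector $\partial_x+\sum_i\phi^{(i+1)}\partial_{y_i}$. This vector is tangent to the orbit, so at each $x_0$ it is induced by some $A\neq0$. Comparing coefficients gives
$$Q_A^{(i)}(x_0)=0\qquad(0\le i\le7).$$
Since $\dim\mathfrak{sl}_3=8$, the Wronskian of the eight functions $Q_A$ attached to a basis vanishes at every $x_0$. These functions are holomorphic, so they are linearly dependent. Thus $Q_A\equiv0$ for some $A\ne0$.

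By analytic continuation, this $A$ lies in
$$\mathfrak s=\{A\in\mathfrak{sl}_3(\mathbb C): A_{f(z)}\in\operatorname{im}df_z\ \text{ for all }z\in U\}.$$
The subspace $\mathfrak s$ is $\tau(\Gamma)$-invariant. It is proper, because $\mathfrak{sl}_3(\mathbb C)$ spans every tangent space of $\mathbb P^2$. This contradicts density and the irreducibility of the adjoint representation. ∎

## 4. The self-map of the ball attached to a nonarithmetic lattice

**Proposition 2.** *Suppose that $\Gamma$ is not arithmetic. Then there are a homomorphism $\tau:\widetilde\Gamma\to\mathrm{SU}(2,1)$, a sign $\varepsilon=\pm1$ and a $\tau$-equivariant holomorphic map $f:\mathbb B\to\mathbb B$ such that:*

1. *$\tau(\zeta)=\zeta^{\varepsilon}$ for $\zeta\in\mu_3$;*
2. *$f$ has generic rank two;*
3. *$f$ is not an automorphism of $\mathbb B$.*

*Proof.* By (R2) and (R4), there is $\sigma\in\operatorname{Aut}(\mathbb C)$ with $\sigma|_k\ne\mathrm{id}$ such that $\sigma(\widetilde\Gamma)$ is not relatively compact. Put $\tau(\gamma)=\sigma(\gamma)$. The induced map $\Gamma\to\mathrm{PGL}_3(\mathbb C)$ is injective with Zariski dense image. By (R1) and (R3), $\tau|_{\Gamma_0}$ underlies a variation $(H^p,h)$.

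This variation is equivariant under all of $\widetilde\Gamma$. Indeed, let $\gamma\in\widetilde\Gamma$. Since $\Gamma_0$ is normal, the spaces $\tau(\gamma)^{-1}H^p(\gamma z)$ and the form $\tau(\gamma)^*h$ define another polarized variation on the same local system, with the same Hodge numbers. By uniqueness the decompositions agree, and $\tau(\gamma)^*h=\lambda h$ with $\lambda$ real. Taking determinants gives $\lambda=1$.

Since $\tau(\widetilde\Gamma)$ is not relatively compact, $h$ is indefinite. So the dimensions of the nonzero $H^p$, in decreasing order of $p$, are $(1,1,1)$, $(1,2)$ or $(2,1)$.

In the case $(1,1,1)$, the top Hodge line $F^p$ defines an equivariant holomorphic map $\mathbb B\to\mathbb P^2$. Its differential takes values in $\operatorname{Hom}(F^p,F^{p-1}/F^p)$, which has dimension at most one. This contradicts Lemma 1.

Composing $\sigma$ with complex conjugation reverses the order of the Hodge numbers. It preserves the condition $\sigma|_k\neq\mathrm{id}$, because $k\subset\mathbb R$. So we may assume that we are in the case $(1,2)$.

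After conjugating $\tau$ and possibly changing the sign of $h$, we may assume that $h$ is the form defining $\mathrm{SU}(2,1)$. The top Hodge line is then negative, so it defines an equivariant holomorphic map $f:\mathbb B\to\mathbb B$.

Statement (1) holds because $\sigma$ restricts to an automorphism of $\mu_3$. Statement (2) is Lemma 1. If $f$ were an automorphism, it would be an element of $\mathrm{PU}(2,1)$ conjugating each $\gamma\in\Gamma$ to $\tau(\gamma)$. Then $\sigma$ would fix every $\operatorname{tr}\operatorname{Ad}\gamma$, contrary to its choice. ∎

The equivariant line bundle $f^*K_{\mathbb B}$ descends to a line bundle $M$ on $X$. The Jacobian of $f$ is a nonzero section of $K_X-M$. Let $D\geq 0$ be its divisor, so that
$$K_X=M+D .$$

**Proposition 3.** *The classes $M$ and $D$ are nef, and $M^2>0$, $D^2>0$.*

*Proof.* Let $\omega$ be the Chern form of the invariant metric on $K_{\mathbb B}$. It is an invariant Kähler form. On $X$, the forms
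$$\omega,\qquad f^*\omega,\qquad \beta=\omega-f^*\omega$$
represent $K_X$, $M$ and $D$. The form $f^*\omega$ is semipositive and generically positive. So $M$ is nef and $M^2>0$.

Fix $z\in\mathbb B$, and move $z$ and $f(z)$ to the origin by automorphisms. The Schwarz lemma gives $\|df_0\|\le1$. Thus $\beta\ge0$, and $D$ is nef.

We also need the equality case. Suppose that $|df_0(v)|=|v|=1$, and put $w=df_0(v)$. The function $t\mapsto\langle f(tv),w\rangle$ is a self-map of the unit disc fixing $0$ with derivative 1, so it is the identity. The component of $f(tv)$ orthogonal to $w$ then has squared norm at most $1-|t|^2$, so it vanishes by the maximum principle. Hence
$$f(tv)=t\,df_0(v).$$
This has two consequences.

(i) If $v\neq0$ lies in $\ker\beta_z$, then the complex geodesic through $z$ tangent to $v$ is everywhere tangent to $\ker\beta$.

(ii) The form $\beta$ is nowhere zero. Otherwise $f$ would be a unitary linear map in the above coordinates, contradicting Proposition 2(3).

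By (ii), $K_XD=\int_X\omega\wedge\beta>0$. So $D=\sum m_iC_i$ is nonzero.

Suppose that $D^2=0$. Then $\beta\wedge\beta$ vanishes identically, so by (ii) $\ker\beta$ is a smooth field of complex lines. By (i), it is tangent to a smooth foliation of $\mathbb B$ whose leaves are complex geodesics. Moreover
$$0=D^2=\sum m_i\int_{C_i}\beta ,$$
and every term is nonnegative. So each $C_i$ is tangent to the foliation along its smooth locus. It follows that every irreducible component of the preimage of $D$ in $\mathbb B$ is a leaf.

Leaves are smooth and pairwise disjoint. Hence the $C_i$ are smooth, pairwise disjoint and totally geodesic. A complex geodesic is the intersection of $\mathbb B$ with a line, so its normal bundle is $\mathcal O(1)$, with Chern form $-\omega/3$. Therefore $C_i^2=-K_XC_i/3<0$. This gives $D^2=\sum m_i^2C_i^2<0$, a contradiction. ∎

**Proposition 4.** *The class $K_X-\varepsilon M$ is divisible by 3 in $\operatorname{Pic}(X)$. If $\Gamma$ lifts to $\mathrm{SU}(2,1)$, then both $K_X$ and $M$ are divisible by 3.*

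*Proof.* Let $L=\mathcal O_{\mathbb P^2}(-1)|_{\mathbb B}$. There is an $\mathrm{SU}(2,1)$-equivariant isomorphism $L^{3}\cong K_{\mathbb B}$. The group $\widetilde\Gamma$ acts on $L$, and it acts on $f^*L$ through $\tau$. A central element $\zeta$ acts on these bundles by $\zeta$ and $\zeta^\varepsilon$ respectively.

So $\mu_3$ acts trivially on $L\otimes(f^*L)^{-\varepsilon}$, and this bundle descends to $X$. Its cube is $K_X-\varepsilon M$. If $\Gamma$ lifts, then $L$ and $f^*L$ descend separately. ∎

## 5. Proofs of Theorems A and B

*Proof of Theorem A.* Suppose that $\Gamma$ is not arithmetic, and write $K=K_X$ and $e=e(X)$. We have $K^2=3e=9\chi(\mathcal O_X)$.

By Proposition 4, $M^2\equiv \varepsilon KM\equiv K^2\equiv 0\pmod 3$. So $MD$ and $D^2$ are also divisible by 3. By adjunction, $MD=KD-D^2$ is even. We can therefore write
$$M^2=3a,\qquad D^2=3b,\qquad MD=6c$$
with integers $a,b,c$.

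Proposition 3 gives $a,b\ge1$ and $c\ge0$. The Hodge index theorem gives
$$ab\le4c^2,\tag{1}$$
so $c\ge1$. Expanding $K^2=(M+D)^2$ gives
$$e=a+b+4c,\qquad\text{hence}\qquad a+b+c\equiv0\pmod3.\tag{2}$$

*Suppose $\varepsilon=-1$.* Then $K+M=2M+D$ is divisible by 3, so 9 divides
$$(2M+D)^2=12a+24c+3b.$$
Thus $a+b+2c\equiv0\pmod3$. With (2) this gives $3\mid c$, and so $e\ge14$.

*Suppose $\varepsilon=1$.* Then $D$ is divisible by 3, so $3\mid b$. If $c=1$, then (2) gives $a\equiv2\pmod 3$, so $ab\ge6$, contradicting (1). Hence $c\ge2$ and $e\ge1+3+8=12$.

Finally, if $\Gamma$ lifts to $\mathrm{SU}(2,1)$, then $M$ and $D$ are both divisible by 3. So $a,b,c$ are positive multiples of 3, and $e\ge18$. ∎

*Proof of Theorem B.* Let $S$ be minimal of general type with $\chi(\mathcal O_S)=1$ and $K_S^2=9$. Noether's formula gives $e(S)=3$, so $K_S^2=3e(S)$. By Miyaoka [Mi] and Yau [Ya], $K_S$ is ample and $S$ is a ball quotient. Its lattice is arithmetic by Theorem A, and (R5) gives the first assertion.

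In particular $q(S)\le1$. So $p_g=q=2$ forces $4\le K^2\le 8$. All five values occur, as recalled in the introduction. ∎

## 6. Proof of Theorem C

This section is independent of Sections 2–5.

### 6.1. The data

Let $A$ be an abelian surface containing smooth genus 2 curves $C_1,C_2$ with
$$C_1\cdot C_2=3 .$$
Each $C_i$ is a principal polarization, and $H_1(C_i,\mathbb Z)\to H_1(A,\mathbb Z)$ is an isomorphism.

Such triples exist. Take a simple principally polarized surface $(A,\Theta)$ with real multiplication by $\mathbb Z[\varphi]$, where $\varphi=(1+\sqrt5)/2$. The unit $\varphi$ is an automorphism of $A$. Put $C_1=\Theta$ and $C_2=\varphi^{-1}(\Theta)$. Then $C_1\cdot C_2=\operatorname{Tr}_{\mathbb Q(\sqrt5)/\mathbb Q}(\varphi^2)=3$.

Up to translation of the curves, deforming a triple amounts to deforming $A$ while keeping two independent divisor classes algebraic. So the triples depend on two parameters, and a very general deformation of any triple has Picard number 2. The form
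$$(xC_1+yC_2)^2=2(x^2+3xy+y^2)$$
has no nontrivial rational zero. Hence a very general $A$ contains no elliptic curve, that is, it is simple.

Put $Y=C_1\times C_2$ and define
$$g:Y\to A,\qquad g(x,y)=x+y .$$
The fibre over $a$ is $C_1\cap(a-C_2)$. These two irreducible curves are distinct, since $C_1^2=2\ne3$. So $g$ is finite of degree 3.

Consider the transfer map
$$g_*:H^1(Y,\mathbb F_2)=H^1(C_1,\mathbb F_2)\oplus H^1(C_2,\mathbb F_2)\longrightarrow H^1(A,\mathbb F_2).$$
Under Poincaré duality, its restriction to the first summand is the Pontryagin product
$$H_1(A,\mathbb F_2)\to H_3(A,\mathbb F_2)=\textstyle\bigwedge^3H_1(A,\mathbb F_2),\qquad\gamma\mapsto\gamma\wedge[C_2].$$
In a suitable basis $[C_2]=a_1\wedge b_1+a_2\wedge b_2$, so this map is an isomorphism. The same holds for the second summand.

Thus $\ker g_*$ has 15 nonzero elements $\eta=(\eta_1,\eta_2)$, and each has $\eta_1\ne0$ and $\eta_2\ne0$. Fix one of them. We also regard it as a local system $\mathbb C_\eta$ and as a line bundle $\eta_1\boxtimes\eta_2$ of order two.

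### 6.2. The surface

Let $A^\circ\subset A$ be the complement of the branch locus of $g$. The monodromy of $g_*\mathbb C_\eta$ on $A^\circ$ consists of signed $3\times3$ permutation matrices. The product of the three signs is the character given by the transfer $g_*\eta$, which is trivial. So the monodromy group $H$ lies in the group $T$ of signed permutation matrices with an even number of minus signs.

The group $T\cong\mathfrak S_4$ is the symmetry group of the tetrahedron with vertices
$$(1,1,1),\quad(1,-1,-1),\quad(-1,1,-1),\quad(-1,-1,1).$$
The action of $H$ on the three coordinate axes defines the cover $Y$. Its action on the six half-axes defines the étale double cover of $Y$ given by $\eta$. We define
$$\alpha:S\to A$$
to be the normal finite cover of degree 4 given by the action on the four vertices.

**Smoothness.** Since $g$ is finite, every point of $A$ has a connected neighbourhood $U$ such that $\eta$ is trivial on $g^{-1}(U)$. So the monodromy on $U\cap A^\circ$ is conjugate to a group of ordinary permutation matrices, by a diagonal sign matrix $d$. One of $d$ and $-d$ lies in $T$, so the conjugation can be done in $T$.

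Permutation matrices fix $(1,1,1)$, and they permute the other three vertices as they permute the axes. A normal cover is determined by its unramified part. Therefore
$$\alpha^{-1}(U)\cong U\sqcup g^{-1}(U)\quad\text{over }U.\tag{3}$$
In particular $S$ is smooth.

**Invariants.** Let $\pi:Z\to A$ be the normal Galois cover with group $H$. The permutation representation on the vertices is $\mathbf 1\oplus\mathbb C^3$. Applying the functor $W\mapsto(\pi_*\mathcal O_Z\otimes W)^H$ gives
$$\alpha_*\mathcal O_S\cong\mathcal O_A\oplus g_*(\eta_1\boxtimes\eta_2).$$
Each $\eta_i$ is nontrivial, so $h^0(C_i,\eta_i)=0$ and $h^1(C_i,\eta_i)=1$. The Künneth formula yields
$$(h^0,h^1,h^2)(\mathcal O_S)=(1,2,1)+(0,0,1)=(1,2,2).$$
So $S$ is connected and $p_g=q=2$.

By (3), every fibre of $\alpha$ has exactly one more point than the corresponding fibre of $g$. Hence $e(S)=e(A)+e(Y)=4$, and Noether's formula gives $K_S^2=8$. Since $\alpha$ is finite, $S$ contains no rational curve. So $S$ is minimal of general type and $K_S$ is ample.

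**The Albanese map.** The group $H$ is transitive on the four vertices and on the three axes, so 12 divides $|H|$. Thus $H$ contains the alternating group and acts primitively on the vertices. Hence $\alpha$ has no proper intermediate cover.

In the factorization $S\to\operatorname{Alb}(S)\to A$, the second map is an isogeny. The first is not birational, because $S$ is of general type. So the isogeny is an isomorphism. This proves assertion (1) of the theorem.

### 6.3. Deformations

We show that every small deformation of $S$ arises from the same construction. After resolving the reduced Kuranishi space, it suffices to treat a family $\mathcal S\to\Delta$ over a polydisc, which we may shrink.

The Albanese maps form a finite map $\mathcal S\to\mathcal A$ of degree 4 over $\Delta$. Using $\mathfrak S_4\cong T$, let $\mathcal Y$ and $\widetilde{\mathcal Y}$ be the normal covers of $\mathcal A$ attached to the axes and the half-axes.

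By (3), each point of the central fibre $A$ has a neighbourhood $\mathcal U\subset\mathcal A$ over which one sheet of $\mathcal S$ maps isomorphically. So the monodromy over $\mathcal U$ fixes a vertex. The stabilizer of a vertex acts on the axes as it does on the other three vertices, and on the half-axes as on two copies of that set. Therefore
$$\mathcal S|_{\mathcal U}\cong\mathcal U\sqcup\mathcal Y|_{\mathcal U},\qquad\widetilde{\mathcal Y}|_{\mathcal U}\cong\mathcal Y|_{\mathcal U}\sqcup\mathcal Y|_{\mathcal U}.$$
It follows that $\mathcal Y\to\Delta$ is a smooth deformation of $Y$, and that $\widetilde{\mathcal Y}\to\mathcal Y$ is an étale double cover extending $\eta$.

Small deformations of $C_1\times C_2$ are products, so $Y_t=C_{1,t}\times C_{2,t}$. By the rigidity lemma, $Y_t\to A_t$ is a sum of maps from the two factors. Each of these induces an isomorphism on $H_1(\,\cdot\,,\mathbb Z)$, so it is an Abel–Jacobi embedding. The intersection number 3 and the conditions on $\eta$ are topological. Hence $S_t$ is obtained from data as in §6.1.

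So the family is open in the moduli space. The surface $S$ determines $A$, and a given $A$ carries only countably many data up to translation. The family therefore has dimension two.

### 6.4. The universal cover and the components

Recall that a surface is *isogenous to a product* if it is a free quotient $(D_1\times D_2)/G$, with $G$ finite and $D_1,D_2$ curves of genus at least 2. These surfaces fill whole connected components of the moduli space [Ca]. To show that $S$ is not one of them, we may therefore assume that $A$ is simple.

Suppose that $S=(D_1\times D_2)/G$. If no element of $G$ exchanges the factors, then $q(S)$ is the sum of the genera of $D_1/G$ and $D_2/G$. So $S$ maps onto a curve of positive genus. This is impossible, because the Albanese map of $S$ is onto a simple abelian surface.

Otherwise, let $G^0\subset G$ be the index two subgroup preserving the factors, and put $B=D_1/G^0$. Then $B$ has genus $q(S)=2$, and there is a finite surjection $S\to\operatorname{Sym}^2B$. The composite $S\to\operatorname{Sym}^2B\to J(B)$ contracts the preimage of the canonical pencil of $B$. But this composite factors as $\alpha$ followed by an isogeny, so it is finite. This is a contradiction.

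So $S$ is not isogenous to a product. A compact quotient of the bidisk by an irreducible lattice has $q=0$ [MS], and a smooth compact quotient by a reducible lattice is isogenous to a product. This proves assertion (2).

Finally, the surfaces of [PRR] have Albanese degree 2, whereas ours have degree 4. This degree is a topological invariant, being the index of the image of $\bigwedge^4H^1(S,\mathbb Z)$ in $H^4(S,\mathbb Z)$. This completes the proof of assertion (3). ∎

## References

[AC] M. Alessandro, F. Catanese, *On the components of the Main Stream of the moduli space of surfaces of general type with $p_g=q=2$*, arXiv:2212.14872.

[BFMS] U. Bader, D. Fisher, N. Miller, M. Stover, *Arithmeticity, superrigidity and totally geodesic submanifolds of complex hyperbolic manifolds*, Invent. Math. 233 (2023).

[BU] G. Baldi, E. Ullmo, *Special subvarieties of non-arithmetic ball quotients and Hodge theory*, Ann. of Math. 197 (2023).

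[BY] L. Borisov, S.-K. Yeung, *Explicit equations of the Cartwright–Steger surface*, arXiv:1804.00737.

[Ca] F. Catanese, *Fibred surfaces, varieties isogenous to a product and related moduli spaces*, Amer. J. Math. 122 (2000).

[CKY] D. Cartwright, V. Koziarz, S.-K. Yeung, *On the Cartwright–Steger surface*, arXiv:1412.4137.

[CMP] C. Ciliberto, M. Mendes Lopes, R. Pardini, *The classification of minimal irregular surfaces of general type with $K^2=2p_g$*, Algebr. Geom. 1 (2014).

[CS] D. Cartwright, T. Steger, *Enumeration of the 50 fake projective planes*, C. R. Math. 348 (2010), 11–13.

[De] P. Deligne, *Un théorème de finitude pour la monodromie*, in Discrete Groups in Geometry and Analysis, Birkhäuser, 1987.

[DJZ] J. Du, Z. Jiang, G. Zhang, *Cohomological rank functions and surfaces of general type with $p_g=q=2$*, arXiv:2309.05097.

[DM] P. Deligne, G. D. Mostow, *Monodromy of hypergeometric functions and non-lattice integral monodromy*, Publ. Math. IHÉS 63 (1986).

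[EG] H. Esnault, M. Groechenig, *Cohomologically rigid local systems and integrality*, Selecta Math. 24 (2018).

[Kl] B. Klingler, *Sur la rigidité de certains groupes fondamentaux, l'arithméticité des réseaux hyperboliques complexes, et les « faux plans projectifs »*, Invent. Math. 153 (2003).

[KM] A. Kappes, M. Möller, *Lyapunov spectrum of ball quotients with applications to commensurability questions*, Duke Math. J. 165 (2016).

[Mi] Y. Miyaoka, *The maximal number of quotient singularities on surfaces with given numerical invariants*, Math. Ann. 268 (1984).

[MS] Y. Matsushima, G. Shimura, *On the cohomology groups attached to certain vector valued differential forms on the product of the upper half planes*, Ann. of Math. 78 (1963).

[Ol] P. Olver, *Applications of Lie Groups to Differential Equations*, 2nd ed., Springer, 1993.

[Pe] M. Penegini, *The classification of isotrivially fibred surfaces with $p_g=q=2$*, Collect. Math. 62 (2011).

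[PP] R. Pignatelli, F. Polizzi, *A family of surfaces with $p_g=q=2$, $K^2=7$ and Albanese map of degree 3*, arXiv:1604.07685.

[PRR] F. Polizzi, C. Rito, X. Roulleau, *A pair of rigid surfaces with $p_g=q=2$ and $K^2=8$ whose universal cover is not the bidisk*, arXiv:1703.10646.

[PY] G. Prasad, S.-K. Yeung, *Fake projective planes*, Invent. Math. 168 (2007), 321–370; addendum, 182 (2010).

[Re] S. Recillas, *Jacobians of curves with $g^1_4$'s are the Prym's of trigonal curves*, Bol. Soc. Mat. Mexicana 19 (1974).

[Ro] M. Rosenlicht, *Some basic theorems on algebraic groups*, Amer. J. Math. 78 (1956).

[Si] C. Simpson, *Higgs bundles and local systems*, Publ. Math. IHÉS 75 (1992).

[We] A. Weil, *On discrete subgroups of Lie groups II*, Ann. of Math. 75 (1962); *Remarks on the cohomology of groups*, ibid. 80 (1964).

[Y1] S.-K. Yeung, *Integrality and arithmeticity of co-compact lattice corresponding to certain complex two-ball quotients of Picard number one*, Asian J. Math. 8 (2004); erratum, 13 (2009).

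[Y2] S.-K. Yeung, *Classification of surfaces of general type with Euler number 3*, J. Reine Angew. Math. 679 (2013).

[Ya] S.-T. Yau, *Calabi's conjecture and some new results in algebraic geometry*, Proc. Nat. Acad. Sci. USA 74 (1977).
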